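# Late-time tails of a mass falling from infinity on a Kerr background

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the late-time behaviour of the linearized gravitational field of a point mass that arrives from infinity on a geodesic of a subextremal Kerr black hole and is then scattered or captured. We assume no symmetry, slow motion or slow rotation, and we sum over all angular modes. For hyperbolic orbits the strain at null infinity approaches its memory value like $B/u$, with $B$ explicit. This proves the classical logarithmic soft graviton theorem of Laddha and Sen to first order in the mass ratio, and the rate $r\Psi_4\sim u^{-3}$ predicted by Gajic and Kehrberger. After a capture, the curvature at bounded radius decays like $\tau^{-4}$ for hyperbolic orbits and $\tau^{-14/3}$ for parabolic ones, and never at Price's rate $\tau^{-7}$. Consequently, every off-axis capture by a rotating black hole makes the linearized curvature singular at the Cauchy horizon.

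## 1. Introduction

The inverse metric of a Kerr black hole with $|a|<M$ is $-2l^{(\alpha}n^{\beta)}+2m^{(\alpha}\bar m^{\beta)}$, where in Boyer–Lindquist coordinates

$$
l=\frac{(r^2+a^2,\Delta,0,a)}{\Delta},\quad n=\frac{(r^2+a^2,-\Delta,0,a)}{2(r^2+a^2\cos^2\theta)},\quad m=\frac{(ia\sin\theta,0,1,i/\sin\theta)}{\sqrt2\,(r+ia\cos\theta)}.
$$

Here $\Delta=(r-M)^2-\kappa^2$ with $\kappa=\sqrt{M^2-a^2}$, and the event horizon $\mathcal H^+$ lies at $r_+=M+\kappa$. Let $r_*=r+2M\log r+o(1)$ be the tortoise coordinate, $u=t-r_*$, and $\phi_*=\phi-\int_r^\infty a\Delta^{-1}dr$. Fix a function $\tau$, with $\tau-t$ depending only on $r$, that equals $t+r_*$ near $\mathcal H^+$ and $u$ for large $r$.

Let $\Psi_0=C_{lmlm}$ and $\Psi_4=C_{n\bar mn\bar m}$ be the extreme components of the linearized Weyl tensor. Their horizon-regular versions and the radiation field are

$$
\Upsilon_{+2}=\Delta^2\Psi_0,\qquad \Upsilon_{-2}=\Delta^{-2}(r-ia\cos\theta)^4\Psi_4,\qquad \Phi=\lim_{r\to\infty}r\Psi_4=-\tfrac12\partial_u^2h .
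$$

The limit is taken at fixed $u$, and $h$ represents the strain $r(h_+-ih_\times)$ at null infinity $\mathcal I^+$.

### 1.1. Heuristic late-time laws

Price's law [Pr] concerns perturbations with localized initial data. It was proved on Schwarzschild by Ma and Zhang [MZ1], on slowly rotating Kerr in [MZ2], and for all $|a|<M$ by Millet [Mi].

A two-body system has been radiating since the infinite past, so its data are not localized. Two lines of argument predict that it has a much slower tail. Laddha and Sen [LS1, LS2] found logarithms in the soft graviton theorem and deduced a $1/u$ correction to the memory effect. Gajic and Kehrberger [GK] predicted from the failure of peeling that infalling masses give $\Phi\sim u^{-3}$.

We prove both rate predictions when one of the two bodies is a test mass. The table compares our results with Price's law. Here $E$ is the energy of the mass per unit rest mass.

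| | $\Phi$ on $\mathcal I^+$ | $\Upsilon_{\pm2}$ at bounded $r$ |
|---|---|---|
| localized data (Price's law) | $u^{-6}$ | $\tau^{-7}$ |
| capture, $E=1$ | $u^{-11/3}$ | $\tau^{-14/3}$ |
| capture, $E>1$ | $u^{-3}$ | $\tau^{-4}$ |
| scattering, $E>1$ | $u^{-3}$ | not treated |

### 1.2. Main results

Let $\gamma$ be a timelike geodesic that comes from infinity and either returns there or crosses $\mathcal H^+$. Then $E\ge1$, and the asymptotic speed is $v=\sqrt{1-E^{-2}}$. We call the ends of $\gamma$ at infinity its *legs*. Let $e_\pm\in S^2$ be the limiting angular position as $t\to\pm\infty$.

Let $f$ be the source of the Teukolsky equation for a mass $\mu$ moving on $\gamma$. Let $\chi$ be a cutoff equal to $1$ near $0$. The *retarded field* is the limit as $R\to\infty$ of the retarded solutions with sources $\chi(r/R)f$. No initial data are chosen.

For $\mathbf n\in S^2$ put $\mathbf m=(e_\theta+ie_\phi)/\sqrt2$ and

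$$
A_\pm=\frac{4\mu Ev^2\,(e_\pm\cdot\bar{\mathbf m})^2}{1\mp v\,e_\pm\cdot\mathbf n},\qquad P_\pm=\frac89\Big(\frac{9M}2\Big)^{2/3}\mu\,(e_\pm\cdot\bar{\mathbf m})^2 .
$$

For a captured mass set $A_+=0$.

**Theorem 1.1** (Asymptotics at null infinity). *The retarded field exists and is smooth away from $\gamma$, up to $\mathcal H^+$. It has a smooth radiation field $\Phi=-\frac12\partial_u^2h$, where $h\to A_-$ as $u\to-\infty$. Let $\eta>0$.*

1. *If $E>1$, then as $u\to\pm\infty$*
$$
h=A_\pm+\frac{B_\pm}{u}+O(|u|^{-2+\eta}),
$$
*where*
$$
B_+=M\frac{(1-v)^2(1+2v)}{v^3}A_+-2MA_-,\qquad B_-=M\frac{3v^2-1}{v^3}A_- .
$$

2. *If $E=1$, then $h=P_-|u|^{-2/3}+O(|u|^{-4/3})$ as $u\to-\infty$. For a scattered mass the same holds with $P_+$ as $u\to+\infty$. For a captured mass,*
$$
h=-\frac{8\pi}{3\sqrt3}\,MP_-\,u^{-5/3}+O(u^{-2+\eta})\qquad(u\to+\infty).
$$

*The expansions are uniform on $S^2$ and may be differentiated by $u\partial_u$ and in the angles.*

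**Theorem 1.2** (Asymptotics at bounded radius and on the horizon). *Suppose the mass is captured, and fix $r_0$. Let $\nu=4$ if $E>1$ and $\nu=14/3$ if $E=1$. Then for $r_+\le r\le r_0$, in the coordinates $(\tau,r,\theta,\phi_*)$,*

$$
\begin{aligned}
\Upsilon_{-2}&=\tfrac12\,\mathcal E\,\tau^{-\nu}(e_-\cdot\bar{\mathbf m})^2+O(\tau^{-\nu-1/4}),\\
\Upsilon_{+2}&=2\,\mathcal E\,\tau^{-\nu}\sum_{|m|\le2}w_m(r)\,[(e_-\cdot\mathbf m)^2]_m+O(\tau^{-\nu-1/4}).
\end{aligned}
$$

*Here $[\,\cdot\,]_m$ is the $m$-th azimuthal component, and $w_m$ is the monic quartic that solves $\Delta w''+2(iam-r+M)w'=4w$. The constant is*

$$
\mathcal E=18M\mu Ev^2\int_{-1}^1\frac{(1-\xi^2)^2}{1-v\xi}\,d\xi\quad(E>1),\qquad 
\mathcal E=\frac{11264\,\pi}{729\sqrt3}\Big(\frac{9M}2\Big)^{2/3}M\mu\quad(E=1).
$$

*The expansions may be differentiated by $\tau\partial_\tau$, by $\partial_r$ and in the angles.*

**Corollary 1.3** (Blow-up at the Cauchy horizon). *Suppose in addition that $a\ne0$ and that $e_-$ is not on the rotation axis. Then every smooth continuation of $\Upsilon_{+2}$, as a source-free solution in the black hole interior near timelike infinity, satisfies*

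$$
\int_{\Sigma}\tau^{2\lceil\nu\rceil}|\Upsilon_{+2}|^2\,d\tau\,d\mathrm{vol}_{S^2}=\infty
$$

*on hypersurfaces $\Sigma$ that end transversally at the Cauchy horizon $\{\tau=\infty\}$. In particular, the linearized curvature is unbounded in a frame regular there.*

**Remark 1.4.**

i) (Sharpness). Always $\mathcal E>0$. Also $B_+\not\equiv0$, unless $v^2=1/3$ and the mass leaves with exactly its initial velocity. No genericity assumption is needed.

ii) (Universality). The coefficients $B_\pm$ and $\mathcal E$ depend only on the two masses and the asymptotic velocities. The spin of the black hole and the strong-field part of the orbit enter only through $e_+$.

iii) (Several bodies). By superposition, the expansions extend to finitely many test masses.

iv) (Scope). The results concern the Teukolsky scalars to first order in $\mu$. We do not reconstruct the metric, and we do not prove the failure of peeling that is also predicted in [GK].

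### 1.3. Outline of the proof

#### 1.3.1. Overview of the approach

The source is singular and extends to both timelike infinities, and for $E>1$ every angular mode contributes to $B_\pm$. The proof has four steps.

A) We cut the source into dyadic pieces and make each piece smooth. Known decay estimates then give bounds that lose a power independent of the number of derivatives. These bounds dispose of high frequencies and very high modes. By interpolation, they also turn size estimates into derivative estimates.

B) After a complex shift of $r$, the radial equation is a Coulomb wave equation up to *second-order* errors. We control these errors with constants polynomial in the mode number.

C) We integrate along the legs. Keeping $\log(-i\omega)$ and $\log(i\omega)$ apart separates the late tail from the early one.

D) After a capture, the field at bounded radius is a multiple of the radiated amplitude plus a term holomorphic for $\operatorname{Im}\omega<0$. The second term has no late tail.

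#### 1.3.2. Remarks on the most relevant works

The memory $A_+-A_-$ is classical [BT]. The formulas for $B_\pm$ are the test-mass case of those in [LS1, LS2, SS, SSS]. Their derivations, including the recent ones [BC, CFLN], use formal perturbation theory or assumed asymptotic expansions. Our contribution to Theorem 1.1 is the proof.

The parabolic tail and the slow-motion limit of Theorem 1.2 agree with a formal application of the hereditary formulas of Blanchet and Damour [BD]. Tails driven by particles are studied numerically and heuristically in [Ca, DAC].

On the rigorous side, Kehrberger [Ke] treated a scalar model of infalling masses. Kehrberger and Masaood [KM] obtained early-time asymptotics for fixed modes of linearized gravity on Schwarzschild, from data suggested by post-Newtonian theory. We know of no earlier proof of these late-time laws for gravitational perturbations of a black hole.

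The use of Coulomb functions goes back to [Le, MST]. Lemma 4.1 reflects the fact, known from [MST], that the renormalized angular momentum has no term linear in $\omega$. Step D is related to Leaver's branch cut formula [Le], and to the inward propagation of asymptotics in [AAG, MZ1].

### 1.4. Other relevant works

See [Hi1] for the scalar Price's law on Kerr, [ST] for boundedness of Teukolsky fields, and [LO] for tails on dynamical backgrounds. Nonlinear stability of subextremal Kerr is the subject of [Hi2, Sz]. Horizon tails are the input for the instability results [Sb, LSb, Gu] on the Cauchy horizon.

### Overview of the paper

Section 2 collects the equations and the results we quote. Sections 3, 4, 5 and 6 carry out steps A, B, C and D.

## 2. Preliminaries

### 2.1. General conventions

Throughout, $s=\pm2$, $\nabla$ denotes angular derivatives, and $\eta>0$ is arbitrarily small. We write $\hat f(\omega)=\int e^{i\omega t}f\,dt$. For $\Upsilon$ and $\Phi$ the transform is taken in $\tau$ and $u$. Powers and logarithms of $\pm i\omega$ are principal, and $W(y_1,y_2)=y_1y_2'-y_1'y_2$. Constants may depend on $M$, $a$, $\mu$, $\gamma$ and $r_0$, and we may take $r_0$ large.

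By *interpolation* we mean the following standard fact. Suppose a function on a unit box is $O(X^{-\alpha})$ in some Sobolev norm, possibly of negative order. Suppose all its derivatives are $O(X^N)$, with $N$ independent of their order. Then all its derivatives are $O(X^{-\alpha+\eta})$.

### 2.2. Teukolsky master equation

For $\varphi=\Delta^{-s/2}\Upsilon_s$, Teukolsky's equation [Te] is $L_s\varphi=f$, where

$$
\begin{aligned}
L_s&=\partial_r\Delta\partial_r-\Delta^{-1}\big((r^2+a^2)\partial_t+a\partial_\phi-s(r-M)\big)^2-4sr\partial_t+\mathcal Q_s,\\
\mathcal Q_s&=\bar\eth\eth-s+a^2\sin^2\theta\,\partial_t^2+2a\partial_t\partial_\phi-2isa\cos\theta\,\partial_t .
\end{aligned}
$$

The operators $\partial_t$, $\partial_\phi$ and $\mathcal Q_s$ commute with $L_s$. The transpose of $L_s$ is $L_{-s}$, which is also the image of $L_s$ under $(t,\phi)\mapsto(-t,-\phi)$.

We need only the following features of the source in [Te]. It is a stationary second-order operator applied to the stress tensor $\mathbf T$. For large $r$,

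$$
f=r^2\sum_iD_i\mathbf T_i .
$$

Here $\mathbf T_i$ runs over $\mathbf T_{ll},\mathbf T_{lm},\mathbf T_{mm}$ if $s=2$, and over $\mathbf T_{nn},\mathbf T_{n\bar m},\mathbf T_{\bar m\bar m}$ if $s=-2$. Each $D_i$ has order two in $r\partial_t,r\partial_r,\nabla$, with coefficients smooth in $1/r$. At $1/r=0$ we have $D_{ll}=4\pi\eth^2$ and $D_{nn}=4\pi\bar\eth^2$.

### 2.3. Spheroidal harmonic decomposition

Fix a frequency $\omega$ and an azimuthal number $m$. Then $\mathcal Q_s-2am\omega$ is a perturbation of norm $O(|\omega|)$ of an operator whose eigenvalues are at least $6$ apart. So the eigenfunctions $S_{\ell m}$ and eigenvalues $\lambda_{\ell m}$ of $-\mathcal Q_s$ are holomorphic in a disc $|\omega|\le\omega_0$ independent of $\ell\ge2$ and $m$. The $S_{\ell m}$ are orthonormal for real $\omega$. At $\omega=0$ they are the spin-weighted harmonics $Y_{\ell m}$.

Since $\langle\cos\theta\,Y_{\ell m},Y_{\ell m}\rangle=-ms/(\ell(\ell+1))$,

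$$
\lambda_{\ell m}=\ell(\ell+1)-s^2-2am\omega\Big(1+\frac{s^2}{\ell(\ell+1)}\Big)+O(\omega^2).\tag{2.1}
$$

Put $y=\Delta^{1/2}\langle\hat\varphi,S_{\ell m}\rangle$ and $g=\Delta^{-1/2}\langle\hat f,S_{\ell m}\rangle$. Then

$$
y''+Qy=g,\qquad Q=\frac{\big((r^2+a^2)\omega-am-is(r-M)\big)^2+\kappa^2}{\Delta^2}+\frac{4is\omega r-\lambda_{\ell m}}{\Delta}.\tag{2.2}
$$

### 2.4. The legs

Upper signs refer to the outgoing leg and lower signs to the incoming one. We parametrize a leg by $r$. For $E>1$ the geodesic equations give

$$
t(r)=br+c_\pm\log r+(\text{smooth in }1/r),\qquad b=\pm\frac1v,\qquad c_\pm=\pm M\frac{3v^2-1}{v^3},
$$

and the angular position is smooth in $1/r$.

For $E=1$ we put $c_\pm=0$. Then $t(r)$ is $\pm\varkappa r^{3/2}$, with $\varkappa=\frac23(2M)^{-1/2}$, times a smooth function of $r^{-1/2}$ that tends to $1$. The angular position is smooth in $r^{-1/2}$.

In both cases $\dot\gamma\cdot m=O(1/r)$. Hence, on a leg,

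$$
g=r^{-1}|t'(r)|\,e^{i\omega t(r)}\,\Pi .\tag{2.3}
$$

Here $\Pi$ is a polynomial of degree at most two in $\omega rt'(r)$. Its coefficients are smooth in $(1/r,\omega)$, or in $(r^{-1/2},\omega)$ if $E=1$, and each of their derivatives is bounded by a power of $\ell$. At $1/r=\omega=0$ the polynomial reduces to the constant

$$
p=4\pi\mu E\,(1\mp sv/2)^2\,d_{\ell m},\qquad d_{\ell m}=\langle\eth_s\delta_{e_\pm},Y_{\ell m}\rangle,\qquad \eth_{+2}=\eth^2,\quad\eth_{-2}=\tfrac14\bar\eth^2 .
$$

### 2.5. Known decay estimates

Let $\tilde t$ be a time function, with $\tilde t-t$ depending only on $r$. We take it equal to $t$ for large $r$, with spacelike level sets that cross $\mathcal H^+$. Call $\hat\Upsilon$ *regular* if it is smooth across $r_+$. Call it *outgoing* if all $(r\partial_r)^j\nabla^i\hat\Upsilon$ are bounded by one fixed power of $r$.

**Theorem 2.1** (Millet [Mi]).

(a) *Consider source-free solutions with smooth data on $\{\tilde t=0\}$. If the data and all their $r\partial_r$ and $\nabla$ derivatives are $O(r^{-4})$, then $|(\tau\partial_\tau)^k\Upsilon_s|\le C_k\,r^5\tau^{-3/2}$ for large $\tau$.*

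(b) *If the data have compact support, then $|\Upsilon_s|\le Cr^5\tau^{-7}$ for large $\tau$.*

(c) *For real $\omega\neq0$ and a smooth compactly supported source, the equation at frequency $\omega$ has exactly one regular outgoing solution. The Fourier transform of a retarded solution with smooth compactly supported source is regular and outgoing.*

Parts (a) and (b) are weakened forms of [Mi, Theorems 1.1 and 1.2]. Part (c) is the resolvent construction and contour deformation of that paper, and rests on mode stability [AMPW]. By the closed graph theorem, the constants are bounded by finitely many seminorms of the data. In (b) this holds for data supported in a fixed compact set.

## 3. Weak decay estimates

The bounds in this section lose a power $N$, which may change from line to line. The essential point is that $N$ does not depend on the number of derivatives.

### 3.1. Smooth sources of a given scale

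**Lemma 3.1.** *Let $T\ge1$. Suppose $\Delta^{s/2}f$ is smooth across $\mathcal H^+$ and supported in $\{|\tilde t|+r\lesssim T\}$. Suppose all its derivatives in $T\partial_t$, $r\partial_r$, $\nabla$ are $O(T^2)$. Then the retarded solution satisfies, for all $i,j,k$,*

$$
|\partial_\tau^k\nabla^i\Upsilon|\lesssim(r+T)^N(T+|\tau|)^{-k}\langle\tau\rangle^{-3/2},\tag{3.1}
$$

$$
|(\omega\partial_\omega)^k\nabla^i\hat\Upsilon|\lesssim(r+T)^N\langle T\omega\rangle^{-j}.\tag{3.2}
$$

*For $r\le r_0$ the same bounds hold for all $r$-derivatives. Each constant involves finitely many derivatives of $f$.*

*Proof.* First take data as in Theorem 2.1(a). Between $\{\tilde t=0\}$ and a spacelike hyperboloid on which $\tau$ is bounded, we have $\tilde t\lesssim r$. The equation is a wave equation with first-order coefficients $O(1/r)$ and a potential $O(1/r^2)$. In this region the energy estimate, commuted with $\partial_t,\partial_\phi,\mathcal Q_s$, and Grönwall's inequality give $|\Upsilon|\lesssim r^N$.

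Together with Theorem 2.1(a) and Duhamel's formula, this proves (3.1) for $i=k=0$. Here we use that the solution vanishes for $\tau\le-CT$. For $k>0$ and $\tau\ge CT$, use Theorem 2.1(a) again. For $k>0$ and $|\tau|\le CT$, apply the case $k=0$ to $\partial_t^kf$. Angular derivatives follow by commuting with $\mathcal Q_s$ and $\partial_\phi$ and using elliptic regularity on spheres.

For radial derivatives, use the ingoing coordinates $(t+r_*,r,\theta,\phi_*)$. Differentiating the equation gives

$$
\big(\Delta\partial_r+2(r^2+a^2)\partial_t+2a\partial_\phi+2(j-s)(r-M)\big)\partial_r^j\Upsilon=\sum_{j'<j}D_{j'}\partial_r^{j'}\Upsilon+\partial_r^{j-1}(\Delta^{s/2}f),
$$

where the $D_{j'}$ contain only $\partial_t$ and $\nabla$. For $j\ge3$ this is a damped transport equation whose backward characteristics stay in $r\le r_0$. On unit boxes, the anisotropic Gagliardo–Nirenberg inequality bounds the sum by $\epsilon\sup|\partial_r^j\Upsilon|$ plus finitely many $\partial_t$ and $\nabla$ derivatives of $\Upsilon$. Integrating along characteristics and absorbing the first term proves the claim.

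Finally, (3.2) is the Fourier transform of (3.1). ∎

Apply the lemma to sources of the form $\chi(\tilde t/T)G$. This shows that if $G$ is supported in $r\le T$ and $T|\omega|$ is small, then the regular outgoing solution with source $G$ satisfies

$$
|\hat\Upsilon|\lesssim(r+T)^N\|\Delta^{s/2}G\|_{C^N}.\tag{3.3}
$$

**Lemma 3.2.** *In Lemma 3.1 let $s=-2$ and $\omega\ne0$. Then $\hat\Phi=\lim_{r\to\infty}r\hat\Upsilon$ exists, and uniformly in $r$*

$$
|(\omega\partial_\omega)^k\nabla^i(r\hat\Upsilon)|\lesssim(T+|\omega|^{-1})^N\langle T\omega\rangle^{-j}.\tag{3.4}
$$

*Proof.* We suppress factors of the form of the right side of (3.4). Let $\sigma=s-2iM\omega$ and $w=e^{-i\omega r}r^{\sigma}\Delta^{1/2}\hat\varphi$. Then $w$ equals $r\hat\Upsilon$ up to an explicit factor that tends to $1$. Beyond the source,

$$
w''+2(i\omega-\sigma/r)w'=r^{-2}Dw,
$$

where $D$ is an angular operator with coefficients $O(\langle\omega\rangle^2)$.

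Suppose $w$ and all its angular derivatives are $O(r^q)$ with $q\ge0$. The integrating factor $e^{2i\omega r}r^{-2\sigma}$ has modulus $r^4$, so $w'=O(r^{q-1})$. Then $w''+2i\omega w'=O(r^{q-2})$. Integrating gives $w(r')-w(r)=O(r^{q-1})$ for $r\le r'\le2r$.

Starting from (3.2), finitely many such steps give $w(r')-w(r)=O(r^{-1/2})$. Interpolation with (3.2) gives $O(r^{-1/4})$ for all $\omega\partial_\omega$ derivatives of this difference. Now sum over dyadic $r$. ∎

### 3.2. Dyadic decomposition of the source

Using radial cutoffs, write $f=f_1+\sum_Rf_R$. For each leg, $R$ runs over the dyadic numbers above a large $R_0\gg r_0$, and $f_R$ is supported where $r\sim R$. A captured geodesic is cut off inside the black hole, so $f_1$ has compact support.

The piece $f_R$ lives at times $\pm t\sim T_R$, where $T_R=R$ if $E>1$ and $T_R=R^{3/2}$ if $E=1$. We treat $f_1$ as the case $R=1$.

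**Lemma 3.3.** *We can write $f_R=L_s\zeta_R+\tilde f_R$ with the following properties. Both terms are supported within distance $\epsilon R$ of $\operatorname{supp}f_R$. The distribution $\zeta_R$ is smooth off $\gamma$. The source $\tilde f_R$ is smooth, and all its derivatives in $T_R\partial_t$, $r\partial_r$, $\nabla$ are $O(R^{-1})$.*

*Proof.* Rescale $t$ and $r$ by $R$. The operators $L_s$ then have uniformly smooth, time-independent coefficients. For each $k$, the distributions $(T_R\partial_t)^kRf_R$ are derivatives of the delta measure on $\gamma$, with uniformly smooth coefficients.

The geodesic is uniformly timelike. Hence its conormals lie in a fixed closed cone of spacelike covectors, on which $L_s$ is uniformly elliptic. Choose a microlocal parametrix on a neighbourhood of this cone, with time-independent symbol and with kernel supported near the diagonal. Let $\zeta_R$ be the result of applying it to $f_R$. The remainder is uniformly smoothing on the cone and commutes with $\partial_t$, which gives the bounds.

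For $R=1$, argue in the same way with the regular variable $\Upsilon_s$. ∎

Let $\Upsilon_R$ be the retarded solution with source $\tilde f_R$. Off $\operatorname{supp}\zeta_R$ it equals the retarded solution with source $f_R$. Lemmas 3.1 and 3.2 apply to it with $T=T_R$.

**Lemma 3.4.** *For $r\le r_0$ we have $|\Upsilon_R|\lesssim T_R^N\langle\tau\rangle^{-6}$.*

*Proof.* For $R=1$ this follows from Theorem 2.1(b). Otherwise, let $\psi$ be a test function supported in the box $\{|t-t_1|\le1,\ r_0\le r\le r_0+1\}$, where $t_1\ge CT_R$. Let $\varphi^*$ be the advanced solution of $L_{-s}\varphi^*=\psi$. Then $\int\varphi_R\psi=\int\tilde f_R\varphi^*$.

By reflection and Theorem 2.1(b), $|\varphi^*|\lesssim T_R^Nt_1^{-7}\|\psi\|_{C^N}$ on $\operatorname{supp}\tilde f_R$. So $\varphi_R$ is $O(T_R^Nt_1^{-7})$ in a negative Sobolev norm on the box. By interpolation with (3.1), all its derivatives there are $O(T_R^N\langle t_1\rangle^{-6})$. For $t_1\le CT_R$ the same bound follows from (3.1) and causality.

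Let $\chi_0(r)$ equal $1$ for $r\le r_0$ and $0$ for $r\ge r_0+1$. Then $\chi_0\varphi_R$ is the retarded solution with source $[L_s,\chi_0]\varphi_R$, and this source has fixed spatial support. Theorem 2.1(b) and Duhamel's formula finish the proof. ∎

## 4. Low-frequency estimates for all modes

We compare (2.2) with a Coulomb wave equation, keeping track of the dependence on $\ell$. We then construct the retarded field.

### 4.1. Reduction to the Coulomb equation

Set

$$
\sigma=s-2iM\omega,\qquad\beta=-M+\frac{isam}{\ell(\ell+1)},\qquad z=r+\beta,\qquad Q_C=\omega^2+\frac{2i\omega\sigma}{z}-\frac{\ell(\ell+1)}{z^2}.
$$

**Lemma 4.1.** *For $|\omega|\le\omega_0$ and complex $r$ with $|r|$ large, $Q-Q_C=O\big(\ell^2(|\omega|^2|r|^{-2}+|r|^{-4})\big)$.*

*Proof.* Put $x=r-M$ and insert (2.1) into (2.2). Up to the stated error, both $Q$ and $Q_C$ equal

$$
\omega^2+\frac{2i\omega\sigma}{x}-\frac{\ell(\ell+1)}{x^2}+\frac{2ams^2\omega}{\ell(\ell+1)x^2}+\frac{2isam}{x^3}.\qquad∎
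$$

The equation $y''+Q_Cy=0$ has the solutions

$$
\begin{aligned}
F&=z^{\ell+1}e^{i\omega z}\,{}_1F_1(\ell+1+\sigma,2\ell+2,-2i\omega z),\\
H&=(-2i\omega)^{\ell+1+\sigma}z^{\ell+1}e^{i\omega z}\,U(\ell+1+\sigma,2\ell+2,-2i\omega z).
\end{aligned}
$$

Their Wronskian is

$$
W_\sigma=W(F,H)=-\frac{(2\ell+1)!}{\Gamma(\ell+1+\sigma)}(-2i\omega)^{\sigma-\ell}.\tag{4.1}
$$

We write $W_s$ for the value of (4.1) at $\sigma=s$. By Kummer's integral, $Z:=F/W_\sigma=(-2i\omega)^{-1-\sigma}\mathcal Z(\sigma,\omega z)$, where

$$
\mathcal Z(\sigma,\rho)=-\frac{(-i\rho)^{\ell+1}}{2^\ell\,\Gamma(\ell+1-\sigma)}\int_{-1}^1(1+\xi)^{\ell+\sigma}(1-\xi)^{\ell-\sigma}e^{-i\rho\xi}\,d\xi .\tag{4.2}
$$

Fix an integer $\ell_0\ge2$ and then a small $\delta>0$. Put

$$
\Lambda=|\omega|^{-\delta},\qquad r_1=\Lambda^K,\qquad r_2=\Lambda^3/|\omega| .
$$

The exponent $K\ge2$ is chosen below and depends on $\ell_0$ but not on $\delta$. We write $X\lessapprox Y$ if $|X|\le C_\delta\Lambda^CY$ with $C$ independent of $\delta$. Such a bound loses an arbitrarily small power of $|\omega|$. We shrink $\omega_0$ as needed.

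**Lemma 4.2.**

(a) *For $\operatorname{Im}\omega\ge0$ and $0<|\omega|\le\omega_0$, the equation $y''+Qy=0$ has an outgoing solution $y^{\rm up}\sim r^{-s}e^{i\omega r_*}$. It is continuous in $\omega$, and holomorphic for $\operatorname{Im}\omega>0$. For $|\omega|r\ge C\ell^2$,*

$$
H=z^{-\sigma}e^{i\omega z}\Big(1+O\Big(\frac{\ell^2}{|\omega|r}\Big)\Big),\qquad e^{i\omega\beta}\frac{y^{\rm up}}{H}=1+O\Big(\frac{\ell^2|\omega|}{r}\Big),
$$

*and the errors may be differentiated by $r\partial_r$.*

(b) *For $|\sigma-s|\le\frac14$ and $\rho\in\mathbb C$, we have $|\mathcal Z(\sigma,\rho)|\le C\ell^C|\rho|^3(1+|\rho|)^Ce^{|\operatorname{Im}\rho|}$.*

(c) *Let $\omega$ be real, $\ell\le\Lambda$ and $2\le q\le\min(\ell,\ell_0)$. For $r_1\le r\le r'\le r_2$ we have $Z(z)H(z')\lessapprox r^{q+1}r'^{-q}$, with a power of $\Lambda$ independent of $K$.*

*Proof.* (a) The substitution $y=z^{-\sigma}e^{i\omega z}w$ gives $(Jw')'=JVw$, where $J=e^{2i\omega z}z^{-2\sigma}$ and $V=O(\ell^2|z|^{-2})$. Integrate from infinity along the ray $z+ix\bar\omega/|\omega|$, $x\ge0$. On this ray $|J|\le Ce^{-|\omega|x}|J(z)|$. The resulting Volterra operator therefore has norm $O(\ell^2/|\omega z|)$. By Lemma 4.1, replacing $Q_C$ by $Q$ changes it by $O(\ell^2|\omega|/|z|)$.

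(b), (c) First let $\omega$ be real and $0<z\le z'$. The product formula for Whittaker functions [GR, 6.669.4] reads

$$
Z(z)H(z')=-\sqrt{zz'}\int_0^\infty e^{i\omega(z+z')\cosh x}\coth^{-2\sigma}(x/2)\,I_{2\ell+1}\big(-2i\omega\sqrt{zz'}\sinh x\big)\,dx .
$$

Uniformly in $n\ge5$, we have $|I_n(iX)|\le C\min(|X|^5,|X|^{-1/3})$ for real $X$; see [La]. Therefore

$$
|Z(z)H(z')|\le C\sqrt{zz'}\,\big(1+|\omega|\sqrt{zz'}\big)^5 .
$$

The power series of ${}_1F_1$ gives $F=z^{\ell+1}(1+O(|\omega z|))$ for $|\omega z|\le c$, uniformly in $\ell$. So $|Z(z)|\le C(z/z'')^{\ell+1}|Z(z'')|$ for $z\le z''=\min(z',c/|\omega|)$. These two bounds give (c) for real arguments. The differential equation extends it to $|\operatorname{Im}z|,|\operatorname{Im}z'|\le C$, because $|Q_C|\le1$ there.

For (b), use the same two bounds with $|\omega|z'=C(\ell^2+|\rho|)$ and divide by $H(z')$. This proves (b) for real $\rho$. By (4.2), $\rho^{-3}\mathcal Z$ is entire of exponential type one, so the Phragmén–Lindelöf principle gives the general case. ∎

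### 4.2. The regular outgoing solution

Beyond its source, a regular outgoing solution equals $\mathfrak a\,y^{\rm up}$. We call $\mathfrak a$ its *amplitude*. For $s=-2$ we have $\hat\Phi=\sum\mathfrak a_{\ell m}S_{\ell m}$.

**Proposition 4.3.** *Let $\omega$, $\ell$ and $q$ be as in Lemma 4.2(c). Let $g=g_0+g_1$, with $g_0$ supported in $r\le8r_1$ and $g_1$ in $4r_1\le r\le r_2/2$. Let $\|g_0\|$ be the norm in (3.3) of the source corresponding to $g_0$. Then*

$$
\hat\Upsilon_{\ell m}\lessapprox\|g_0\|+\int r^{-q}|g_1|\,dr\qquad(r\le r_1),\tag{4.3}
$$

$$
r\hat\Upsilon_{\ell m}\lessapprox\|g_0\|+\int r^{-1}|g_1|\,dr\qquad(s=-2,\ \text{all }r),\tag{4.4}
$$

$$
\mathfrak a-e^{i\omega\beta}\int Zg_1\,dr\lessapprox|\omega|^{2-s}\Big(\|g_0\|+\int r|g_1|\,dr\Big).\tag{4.5}
$$

*Proof.* **Step 1. A Green's function on $[r_1,r_2]$.** Let $G_C=Z(z_<)H(z_>)$ and $\mathcal K=r_<^{q+1}r_>^{-q}$. Define the measure

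$$
\mathcal V=(Q-Q_C)\,dr+\Big(\frac{(y^{\rm up})'}{y^{\rm up}}-\frac{H'}{H}\Big)\delta_{r_2}.
$$

Lemmas 4.1 and 4.2(a) give $\mathcal V\lessapprox r^{-4}dr+r_2^{-3}\delta_{r_2}$.

A solution of $y=G_Cg-G_C\mathcal Vy$ solves (2.2) and continues past $r_2$ as a multiple of $y^{\rm up}$. Conversely, every outgoing solution that vanishes near $r_1$ satisfies this integral equation.

We have $\mathcal K(r,x)\mathcal K(x,r')\le x\,\mathcal K(r,r')$. So each iteration gains a factor $C\Lambda^Cr_1^{-2}$, which is small once $K$ is large. The Neumann series thus gives a kernel $G\lessapprox\mathcal K$. Taking $q=2$ in $G-G_C=-G_C\mathcal VG$, we also get

$$
(G-G_C)(r_2,r')\lessapprox r_2^{-2}r'.\tag{4.6}
$$

**Step 2. Gluing in the black hole.** Let $\chi_1$ vanish for $r\le2r_1$ and equal $1$ for $r\ge3r_1$. By the uniqueness in Theorem 2.1(c),

$$
y=\chi_1Gg_1+y_0,
$$

where $y_0$ is the regular outgoing solution with source $g_0-[\partial_r^2,\chi_1]Gg_1$.

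Let $X$ be the right side of (4.3). Since $r_1\lessapprox1$, this source has norm $\lessapprox X$. By (3.3), the field $\hat\Upsilon$ corresponding to $y_0$ is $\lessapprox X$ for $r\le40r_1$. This proves (4.3).

Now apply Step 1 to $\chi_1(r/10)\,y_0$. This gives $y_0\lessapprox Xr^{-2}$ on $[30r_1,r_2]$. For $r\ge r_2$ we have $|y^{\rm up}|\sim r^{-s}$, so the amplitude of $y_0$ is $\lessapprox|\omega|^{2-s}X$.

For $s=-2$ and large $r$ we have $|r\hat\Upsilon_{\ell m}|\sim r^{-2}|y|$. Hence (4.4) follows from $r^{-2}\mathcal K(r,r')\le1/r'$. To get (4.5), evaluate $y/y^{\rm up}$ at $r_2$ and use (4.6) and Lemma 4.2(a). ∎

### 4.3. Existence of the retarded field

At a frequency $0<|\omega|\le\omega_0$, call the mode $(\ell,m)$ of the piece $R$ *negligible* if $T_R|\omega|>\Lambda$ or $\ell>\Lambda$. In the first case take $j$ large in (3.2) and (3.4), and in the second take $i$ large. This shows that the negligible modes contribute $O(|\omega|^nR^{-n})$, for every $n$, to each of the following:

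- $\hat\Upsilon_R$ on $r\le r_0$;
- $\sup_r|r\hat\Upsilon_R|$, if $s=-2$;
- the amplitudes with $\ell\le\Lambda$, as one sees by evaluating at $r=r_2+CT_R$.

To the other modes we apply Proposition 4.3. The source $\tilde f_R$ has $|g|\lesssim T_RR^{-2}$, and $Z\lessapprox|\omega|^{2-s}r^3$ by Lemma 4.2(b). With norms in $L^2(S^2)$, we obtain

$$
\|\hat\Upsilon_R\|\lessapprox T_RR^{-3},\qquad\|(\hat\Upsilon_R)^{\ell\ge\ell_0}\|\lessapprox T_RR^{-\ell_0-1}\qquad(r\le r_0),\tag{4.7}
$$

$$
\sup_r\|r\hat\Upsilon_R\|\lessapprox T_RR^{-2}\quad(s=-2),\qquad\mathfrak a_R\lessapprox|\omega|^{2-s}T_RR^2\quad(\ell\le\Lambda).\tag{4.8}
$$

By (3.2) and (3.4), the frequencies $|\omega|\ge T_R^{-1+\delta}$ contribute $O(R^{-n})$ to the inverse Fourier transform. Integrating over the remaining frequencies and interpolating gives

$$
|\Upsilon_R|\lesssim R^{-3+\eta}\quad(r\le r_0),\qquad|r\Upsilon_R|\lesssim R^{-2+\eta}\quad(s=-2,\ \text{all }r).\tag{4.9}
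$$

The first bound also holds for all derivatives in $T_R\partial_\tau$, $\partial_r$ and $\nabla$.

The supports of the $\zeta_R$ are locally finite, and $r_0$ is arbitrary. So the retarded field exists, does not depend on $\chi$, and is smooth off $\gamma$.

Each $\Upsilon_R$ has a radiation field $\Phi_R$, by Lemma 3.2, (4.8) and dominated convergence. For bounded $u$ and large $r$ all the $\zeta_R$ vanish, and (4.9) lets us exchange sum and limit. Thus $\Phi=\sum\Phi_R$ exists and $\hat\Phi\in L^1$. Summing (3.4) over $R$ gives

$$
|(\omega\partial_\omega)^k\nabla^i\hat\Phi|\lesssim|\omega|^{-N}\langle\omega\rangle^{-j}.\tag{4.10}
$$

## 5. Asymptotics at null infinity

We expand the amplitudes at low frequency, sum over the modes, and invert the Fourier transform.

### 5.1. Soft expansion of a single mode

For each leg define

$$
h^0_\pm=A_\pm1_{\pm u>0}\quad(E>1),\qquad h^0_\pm=P_\pm|u|^{-2/3}1_{\pm u>0}\quad(E=1).
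$$

**Proposition 5.1.** *For $\ell\le\Lambda$, the amplitude of a leg is*

$$
\mathfrak a=\mathfrak a^0\big[1+2iM\omega\log(-i\omega)-ic_\pm\omega\log(\mp i\omega)\big]+\sum_\alpha C_\alpha(\mp i\omega)^{\alpha-s}+\mathfrak r,\qquad\mathfrak r\lessapprox|\omega|^{1-s}.\tag{5.1}
$$

*If $E>1$, then $\mathfrak a^0$ is a constant times $\omega^{-1-s}$, and only $\alpha=0$ occurs. If $E=1$, then $\mathfrak a^0$ is a constant times $(\mp i\omega)^{-1/3-s}$, and $\alpha\in\{0,\frac13,\frac23\}$. All these constants are independent of the sign of $\omega$ and decay exponentially in $\ell$. Moreover:*

(i) *for $s=-2$, $\ \sum\mathfrak a^0_{\ell m}Y_{\ell m}=\frac12\omega^2\,\widehat{h^0_\pm}$;*

(ii) *$W_s\,\mathfrak a^0_{\ell m}$ is $d_{\ell m}$ times a factor independent of $s$ and $m$.*

*Proof.* We discard the pieces with $T_R|\omega|>\Lambda$, which are negligible. The $\zeta_R$ do not affect amplitudes, so we may use the original source (2.3). For this source $\|g_0\|\lessapprox1$ and $\int r|g_1|\,dr\lessapprox|\omega|^{-1}$. By (4.5), it remains to expand $e^{i\omega\beta}\int Zg_1\,dr$.

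**Step 1. The expansion for $E>1$.** Put $\rho=\omega r$, so that $\rho\lessapprox1$. Taylor's theorem and Lemma 4.2(b) give

$$
\begin{aligned}
g&=\frac{e^{ib\rho}}{vr}\Big[p\,(1+ic_\pm\omega\log r)+\frac{p_1(\rho)}{r}+\epsilon_1\Big],\\
e^{i\omega\beta}Z&=(-2i\omega)^{-1-s}\Big[\big(1+2iM\omega\log(-i\omega)\big)\mathcal Z(s,\rho)+\omega\mathcal Z_1(\rho)+\epsilon_2\Big].
\end{aligned}
$$

Here $\epsilon_1\lessapprox r^{-2}$ and $\epsilon_2\lessapprox\omega^2|\rho|$. The polynomial $p_1$ has coefficients $O(\ell^C)$, and

$$
\mathcal Z_1=(2iM\log2+i\beta+\beta\partial_\rho-2iM\partial_\sigma)\mathcal Z\big|_{\sigma=s}.
$$

In the product of the two brackets, the terms of second order are $\lessapprox\omega^2|\rho|$, so they contribute to $\mathfrak r$. So does extending the integral of the remaining terms down to $r=0$.

We are left with integrals of $k(\omega r)e^{ib\omega r}(\log r)^j\,dr/r$, where $j\le1$ and $k$ is one of $p\mathcal Z$, $p\mathcal Z_1$ and $p_1\mathcal Z/\rho$. By Lemma 4.2(b), $k$ is the Fourier transform of a distribution on $[-1,1]$ of bounded order and of norm $O(\ell^C)$. Since $|b|>1$, the phase is non-stationary. Removing the cutoff at $|\rho|\sim\Lambda$, with the integral taken in the Abel sense, therefore costs $O(\Lambda^{-n})$ for every $n$.

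Now rotate the contour to $r=\varrho/(\mp i\omega)$ with $\varrho>0$. The integrals become

$$
\int_0^\infty k(\pm i\varrho)\,e^{-\varrho/v}\big(\log\varrho-\log(\mp i\omega)\big)^j\,\frac{d\varrho}{\varrho}.
$$

This proves (5.1).

Each $k$ vanishes at $0$ to order at least $\ell$. The Schwarz lemma on $|\rho|\le\ell$ then shows that the range $\varrho\le\ell/10$ contributes $O(\ell^C(e/10)^\ell)$. The remaining range is exponentially small in $\ell$ because $v<1$.

**Step 2. The leading term for $E>1$.** By (4.2),

$$
\int_0^\infty\mathcal Z(s,\omega r)e^{ib\omega r}\frac{dr}r=-\frac{\ell!}{2^\ell(\ell-s)!}\int_{-1}^1\frac{(1+\xi)^{\ell+s}(1-\xi)^{\ell-s}}{(b-\xi)^{\ell+1}}\,d\xi .
$$

We also have the identity

$$
\Big(b-\frac s2\Big)^2\int_{-1}^1\frac{(1+\xi)^{\ell+s}(1-\xi)^{\ell-s}}{(b-\xi)^{\ell+1}}\,d\xi=\frac{(\ell+1)(\ell+2)}{\ell(\ell-1)}\,\mathcal I_\ell,\qquad\mathcal I_\ell=\int_{-1}^1\frac{(1-\xi^2)^\ell}{(b-\xi)^{\ell-1}}\,d\xi .
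$$

For $s=-2$, the two sides are the two Euler integrals for the same multiple of ${}_2F_1(\ell+1,\ell-1;2\ell+2;\frac2{1+b})$. The case $s=2$ follows from $(b,\xi)\mapsto(-b,-\xi)$. Since $p/v=4\pi\mu Ev\,(b-s/2)^2d_{\ell m}$, we obtain

$$
\mathfrak a^0=-(-2i\omega)^{-1-s}\,\frac{(\ell+2)!}{(\ell-s)!}\,\frac{4\pi\mu Ev\,\mathcal I_\ell}{2^\ell\ell(\ell-1)}\,d_{\ell m}.
$$

Together with (4.1), this proves (ii).

For (i), note that $\bar\eth^2k(e\cdot\mathbf n)=2(e\cdot\bar{\mathbf m})^2k''(e\cdot\mathbf n)$ for any function $k$. Hence $A_\pm=2\mu Ev^2\,\bar\eth^2k(e_\pm\cdot\mathbf n)$ with $k''(\xi)=b/(b-\xi)$. The Funk–Hecke and Rodrigues formulas give

$$
\langle A_\pm,Y_{\ell m}\rangle=\pm\frac{4\pi\mu Ev\,\mathcal I_\ell}{2^\ell\ell(\ell-1)}\,\langle\bar\eth^2\delta_{e_\pm},Y_{\ell m}\rangle .
$$

So $\mathfrak a^0=\pm\frac{i\omega}2\langle A_\pm,Y_{\ell m}\rangle$ for $s=-2$, which is (i).

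**Step 3. The case $E=1$.** Now $x=\omega r^{3/2}\lessapprox1$. Write $\omega r=xr^{-1/2}$ and $\omega=xr^{-3/2}$, and expand (2.3) and (4.2) in $r^{-1/2}$ at fixed $x$:

$$
e^{i\omega\beta}Zg=(-i\omega)^{2-\sigma}\,r^{5/2}e^{\pm i\varkappa x}\Big[\sum_{j=0}^3r^{-j/2}p_j(x)+\epsilon_3\Big],\qquad\epsilon_3\lessapprox r^{-2}.
$$

The $p_j$ are polynomials, and $p_j=0$ for $\ell>j+2$. The term $\epsilon_3$ contributes to $\mathfrak r$.

We remove the cutoffs and rotate the contour as in Step 1. The $j$-th term then integrates to a constant times $(\mp i\omega)^{(j-7)/3}$. Expanding $(-i\omega)^{2iM\omega}$ gives (5.1).

Only $\ell=2$ contributes to $\mathfrak a^0$, and

$$
W_s\,\mathfrak a^0=4\pi\mu\,d_{2m}\int_{\pm t>0}\Big(\frac{9M}2\Big)^{2/3}|t|^{4/3}e^{i\omega t}\,dt .
$$

This proves (ii). For $s=-2$ we have $1/W_s=-\frac2{15}\omega^4$ and $4\pi\sum_md_{2m}Y_{2m}=\frac{15}2(e_\pm\cdot\bar{\mathbf m})^2$, which gives (i). ∎

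### 5.2. Proof of Theorem 1.1

By (4.8), the compact piece $f_1$ contributes $\lessapprox\omega^4$ to $\hat\Phi$. We sum (5.1) over the legs and over $\ell\le\Lambda$, using $S_{\ell m}=Y_{\ell m}+\omega\,\partial_\omega S_{\ell m}(0)+O(\omega^2)$. The higher modes are negligible and the constants decay exponentially. So in $L^2(S^2)$,

$$
\hat\Phi=\sum_\pm\Big\{\frac{\omega^2}2\widehat{h^0_\pm}\big[1+2iM\omega\log(-i\omega)-ic_\pm\omega\log(\mp i\omega)\big]+\sum_\alpha C^\pm_\alpha(\mp i\omega)^{2+\alpha}\Big\}+O(|\omega|^{3-\eta}),\tag{5.2}
$$

where the $C_\alpha^\pm$ are smooth on $S^2$.

By interpolation with (4.10), the remainder bound also holds for all derivatives in $\omega\partial_\omega$ and $\nabla$. Hence $\Phi$ is smooth. For large $|u|$ it equals the inverse transform of the displayed terms, up to an error $O(|u|^{-4+\eta})$ that is stable under $u\partial_u$ and $\nabla$.

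Away from $u=0$, the inverse transforms are as follows:

- polynomials in $\omega$ give $0$;
- $(\mp i\omega)^{q}$ gives a multiple of $|u|^{-q-1}1_{\pm u>0}$;
- $-\log(\mp i\omega)$ gives $|u|^{-1}1_{\pm u>0}$.

If $E>1$, then $i\omega\,\widehat{h^0_\pm}=\mp A_\pm$. So $\Phi=-B_\pm u^{-3}+O(|u|^{-4+\eta})$ as $u\to\pm\infty$, with

$$
B_+=(2M-c_+)A_+-2MA_-,\qquad B_-=-c_-A_- .
$$

These are the stated values.

If $E=1$, each leg gives $\Phi=-\frac12\partial_u^2h^0_\pm+O(|u|^{-10/3})$ on its own half-line. For a captured mass, the only displayed term that survives at $u>0$ is the one containing $\log(-i\omega)$. The multiplier $2iM\omega\log(-i\omega)$ has kernel $-2Mu^{-2}$ on $u>0$. So this term is $-\frac12\partial_u^2$ of

$$
-2MP_-\int_0^\infty\frac{x^{-2/3}}{(u+x)^2}\,dx=-\frac{8\pi}{3\sqrt3}MP_-\,u^{-5/3}.
$$

Finally, set $h=A_--2\int_{-\infty}^u(u-u')\Phi(u')\,du'$. By (5.2), $\int\Phi\,du=0$ and $2\int u\Phi\,du=A_+-A_-$. So $h\to A_+$ as $u\to+\infty$. Integrating the expansions of $\Phi$ twice proves the theorem. ∎

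## 6. Asymptotics at bounded radius and on the horizon

In this section the mass is captured, so there is only an incoming leg.

### 6.1. A fixed mode

At $\omega=0$, a mode $w(r)Y_{\ell m}(\theta,\phi_*)$ of $\Upsilon_s$ satisfies

$$
\Delta w''+2\big((1-s)(r-M)+iam\big)w'=(\ell+s)(\ell-s+1)w .
$$

This equation has a unique monic polynomial solution, of degree $\ell+s$. For $\ell=2$ it is $1$ if $s=-2$ and $w_m$ if $s=2$.

The exponents at $r_+$ are $0$ and $s-iam/\kappa$. If $s=2$ and $am=0$, the second solution is a multiple of $\Delta$ times a Legendre function of the second kind, so it contains a logarithm. In every case, therefore, the polynomial spans the regular solutions.

The Frobenius method, after clearing a possible pole at $\omega=0$, extends it to a family of regular solutions that is holomorphic near $\omega=0$. Let $y^{\rm in}$ be the corresponding solution of $y''+Qy=0$. At $\omega=0$ we have $y^{\rm in}\sim r^{\ell+1}$.

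The potential $Q$ is invariant under $(s,m,\omega)\mapsto(-s,-m,-\omega)$. This symmetry maps $y^{\rm up}$ to a solution $y^{\rm down}\sim r^se^{-i\omega r_*}$, which is holomorphic for $\operatorname{Im}\omega<0$. Put $W^{\rm up}=W(y^{\rm in},y^{\rm up})$ and $W^{\rm down}=W(y^{\rm in},y^{\rm down})$.

**Lemma 6.1.** *Fix $(\ell,m)$. For small $\omega\ne0$ with $\operatorname{Im}\omega\le0$,*

$$
\mathcal T:=\frac{-2i\omega}{W^{\rm down}}=\frac{(\ell-s)!}{(2\ell+1)!}(2i\omega)^{\ell+s+1}\big(1+O(|\omega|^{1/2})\big),
$$

*and $|y^{\rm down}/W^{\rm down}|\lesssim r^3$ for $r\ge r_0$.*

*Proof.* By the symmetry it suffices to treat $y^{\rm up}$ with $\operatorname{Im}\omega\ge0$. On $r_0\le r\le C/|\omega|$ we have

$$
Q+\ell(\ell+1)r^{-2}=O(r^{-3}+|\omega|r^{-1}),\qquad Q-Q|_{\omega=0}=O(|\omega|r^{-1}).
$$

Volterra iteration gives $y^{\rm in}-y^{\rm in}|_{\omega=0}=O(|\omega|r^{\ell+2})$. At $r=|\omega|^{-1/2}$ we thus have $y^{\rm in}-F=O(|\omega|^{1/2}r^{\ell+1})$, also after applying $r\partial_r$. By Lemma 4.1 and Volterra iteration, this bound persists up to $r=C/|\omega|$.

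Evaluating the Wronskian there with Lemma 4.2(a) gives $W^{\rm up}=W_s(1+O(|\omega|^{1/2}))$. Integrating inward from the same point gives $|y^{\rm up}/W^{\rm up}|\lesssim r^{-\ell}$. For larger $r$, use Lemma 4.2(a). ∎

For real $\omega$ we have $W(y^{\rm up},y^{\rm down})=-2i\omega$, and therefore

$$
y^{\rm up}W^{\rm down}-y^{\rm down}W^{\rm up}=-2i\omega\,y^{\rm in}.
$$

Let $g$ have compact support in $r>r_0$. Its amplitude is $\mathfrak a=\int y^{\rm in}g/W^{\rm up}$. For $r\le r_0$ the regular outgoing solution is

$$
y=y^{\rm in}\int\frac{y^{\rm up}g}{W^{\rm up}}\,dr=y^{\rm in}\Big(\mathcal T\,\mathfrak a+\int\frac{y^{\rm down}g}{W^{\rm down}}\,dr\Big).\tag{6.1}
$$

### 6.2. Proof of Theorem 1.2

Fix a large $\tau$, and let $r\le r_0$.

**Step 1. Reduction to low frequencies and finitely many modes.** Choose $\vartheta\in(0,\frac14)$ with $N\vartheta\le1$, where $N$ is the exponent in Lemma 3.4. By that lemma, the pieces with $T_R\le\tau^\vartheta$ contribute $O(\tau^{-5})$. By (4.9), so do the pieces with $R>\tau^3$. From now on we keep only the remaining pieces.

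For these, (3.2) bounds all $\omega\partial_\omega$ derivatives of $\hat\Upsilon$ by a fixed power of $\tau$. Integrating by parts, we may insert the factor $\chi(\tau^{1-\delta}\omega)$ in the inverse Fourier transform, with error $O(\tau^{-n})$ for every $n$.

The remaining pieces have $R\ge\tau^{2\vartheta/3}$. Choose $\ell_0$ with $\frac23\vartheta(\ell_0-1)\ge6$. This choice does not depend on $\delta$. By (4.7), the modes $\ell\ge\ell_0$ contribute $O(\tau^{-5})$.

**Step 2. The terms with no late tail.** For $\ell<\ell_0$ we use (6.1), with $g$ the part of (2.3) that belongs to the remaining pieces.

On $\tau^{-2}\le|\omega|\lesssim\tau^{-1+\delta}$ the amplitude still satisfies (5.1). Indeed, the omitted far pieces are negligible. By (4.8), the omitted near pieces contribute $\lessapprox|\omega|^{2-s}\tau^{3\vartheta}\lesssim|\omega|^{1-s}$.

On $|\omega|\le\tau^{-2}$, (4.8) gives $\mathcal T\mathfrak a\lessapprox\omega^2$. The same bound holds for $\mathcal T$ times each explicit term in (5.1). Using (5.1) in this range as well therefore costs $O(\tau^{-6+\eta})$.

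Now insert (5.1), with the lower signs, into (6.1). Let $D(\omega)$ be the contribution to $\hat\Upsilon$ of all terms except $\mathfrak r$ and the one containing $\log(-i\omega)$. Since $t(r)<0$ on the support of $g$, Lemma 6.1 shows that $D$ extends holomorphically to a lower half-disc, with $|D|\le\tau^C$ there.

Let $\tilde\chi$ be an almost analytic extension of $\chi$, so that $\bar\partial\tilde\chi(\omega)=O(|\operatorname{Im}\omega|^n)$ for every $n$. In the lower half-plane $|e^{-i\omega\tau}|=e^{-\tau|\operatorname{Im}\omega|}$. Stokes' theorem then gives

$$
\int e^{-i\omega\tau}\chi(\tau^{1-\delta}\omega)D(\omega)\,d\omega=O(\tau^{C-n\delta})\qquad\text{for every }n.
$$

**Step 3. The tail.** We have $\mathcal T\mathfrak r\lessapprox\omega^4$, which contributes $O(\tau^{-5+\eta})$. What remains is

$$
y^{\rm in}\,S_{\ell m}\,\mathcal T\,\mathfrak a^0\cdot2iM\omega\log(-i\omega).
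$$

For $\ell\ge3$ this is again $\lessapprox\omega^4$. For $\ell=2$ we replace $\mathcal T$ by its leading term, and we replace the regular mode and $S_{2m}$ by their values at $\omega=0$. The resulting error is $O(\tau^{-\nu-1/2+\eta})$.

Let $s=-2$. Then $\mathcal T\approx\frac25i\omega$, and the static mode is $1$. By Proposition 5.1(i) and Section 5.2, the leading part of $\Upsilon_{-2}$ is $-\frac25\partial_u$ of the $\ell=2$ part of the tail of $\Phi$. Equivalently, it is $\frac15\partial_u^3$ of the $\ell=2$ part of the tail of $h$, evaluated at $u=\tau$.

The function $P_-$ has only an $\ell=2$ part. The $\ell=2$ part of $A_-$ is

$$
4\mu Ev^2(e_-\cdot\bar{\mathbf m})^2\cdot\frac{15}{16}\int_{-1}^1\frac{(1-\xi^2)^2}{1-v\xi}\,d\xi .
$$

Since $\partial_u^3u^{-1}=-6u^{-4}$ and $\partial_u^3u^{-5/3}=-\frac{440}{27}u^{-14/3}$, we obtain the stated values of $\mathcal E$.

For both signs of $s$, the leading term of $\mathcal T/W_s$ at $\ell=2$ is $-(2i\omega)^5/600$. By Proposition 5.1(ii), the result for $s=2$ follows on replacing $\frac14\bar\eth^2$ by $\eth^2$ and the static mode $1$ by $w_m$.

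The total error is $O(\tau^{-\nu-1/3+\eta})$. All derivatives of $\Upsilon_s$ in $\tau\partial_\tau$, $\partial_r$ and $\nabla$ are $O(\tau^N)$, by Lemma 3.1 for $R\le\tau^3$ and by (4.9) for larger $R$. Interpolation gives the differentiated expansions. ∎

### 6.3. Proof of Corollary 1.3

We use the following theorem of Sbierski [Sb, Theorem 1.1]. Let $\psi$ be a smooth solution of the source-free $s=2$ equation in the interior near timelike infinity. Assume the following, with all integrals taken over the late part of $\mathcal H^+$:

- there is a least integer $n_0$ with $\int\tau^{2n_0}|\psi|^2=\infty$, and $n_0\ge2$;
- the same integral diverges for one spin-weighted spherical mode of $\psi$;
- $\int\tau^{2n_0}|\partial_\tau\psi|^2<\infty$;
- $\int\tau^q|\partial^k\psi|^2<\infty$ for all $k\le7$ and some $q\in(2,2n_0)$.

Then $\int_\Sigma\tau^{2n_0}|\psi|^2=\infty$.

Solving the recursion for the coefficients of $w_m$ gives

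$$
w_m(r_+)=-\tfrac23\,iam\,(iam+2\kappa)(a^2m^2+\kappa^2),
$$

which is nonzero when $am\ne0$. If $e_-$ is off the axis, then $[(e_-\cdot\mathbf m)^2]_2\not\equiv0$. By Theorem 1.2, the $(2,2)$ mode of $\Upsilon_{+2}$ on $\mathcal H^+$ is asymptotic to a nonzero multiple of $\tau^{-\nu}$. Moreover, all derivatives of $\Upsilon_{+2}$ are $O(\tau^{-\nu})$, and $\partial_\tau\Upsilon_{+2}=O(\tau^{-\nu-1})$. The four conditions therefore hold with $n_0=\lceil\nu\rceil$ and $q=3$. ∎

## References

[AAG] Y. Angelopoulos, S. Aretakis, D. Gajic, *Late-time asymptotics for the wave equation on spherically symmetric, stationary spacetimes*, Adv. Math. 323 (2018).

[AMPW] L. Andersson, S. Ma, C. Paganini, B. Whiting, *Mode stability on the real axis*, J. Math. Phys. 58 (2017).

[BC] G. Boschetti, M. Campiglia, *An asymptotic proof of the classical log soft graviton theorem*, arXiv:2603.09844.

[BD] L. Blanchet, T. Damour, Phys. Rev. D 37 (1988) 1410, and Phys. Rev. D 46 (1992) 4304.

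[BT] V. Braginsky, K. Thorne, *Gravitational-wave bursts with memory and experimental prospects*, Nature 327 (1987).

[Ca] V. Cardoso et al., *Hushing black holes: tails in dynamical spacetimes*, arXiv:2405.12290.

[CFLN] G. Compère, D. Fontaine, W.-B. Liu, K. Nguyen, *Gravitational multipoles, antipodal matching relations, and the logarithmic soft graviton theorem*, arXiv:2609.39253.

[DAC] M. De Amicis, S. Albanesi, G. Carullo, *Inspiral-inherited ringdown tails*, arXiv:2406.17018.

[GK] D. Gajic, L. Kehrberger, *On the relation between asymptotic charges, the failure of peeling and late-time tails*, arXiv:2202.04093.

[GR] I. Gradshteyn, I. Ryzhik, *Table of Integrals, Series, and Products*, Academic Press.

[Gu] S. Gurriaran, *Non-linear instability of the Kerr Cauchy horizon near $i_+$*, arXiv:2603.17911.

[Hi1] P. Hintz, *A sharp version of Price's law for wave decay on asymptotically flat spacetimes*, Comm. Math. Phys. 389 (2022).

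[Hi2] P. Hintz, *Nonlinear stability of subextremal Kerr black holes*, arXiv:2606.28253.

[Ke] L. Kehrberger, *The case against smooth null infinity II: a logarithmically modified Price's law*, arXiv:2105.08084.

[KM] L. Kehrberger, H. Masaood, *The case against smooth null infinity V*, arXiv:2401.04179.

[La] L. J. Landau, *Bessel functions: monotonicity and bounds*, J. London Math. Soc. 61 (2000).

[Le] E. Leaver, *Spectral decomposition of the perturbation response of the Schwarzschild geometry*, Phys. Rev. D 34 (1986).

[LO] J. Luk, S.-J. Oh, *Late time tail of waves on dynamic asymptotically flat spacetimes of odd space dimensions*, arXiv:2404.02220.

[LS1] A. Laddha, A. Sen, *Logarithmic terms in the soft expansion in four dimensions*, arXiv:1804.09193.

[LS2] A. Laddha, A. Sen, *Observational signature of the logarithmic terms in the soft graviton theorem*, arXiv:1806.01872.

[LSb] J. Luk, J. Sbierski, *The formation of a weak null singularity in the interior of generic rotating black holes*, arXiv:2604.04877.

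[Mi] P. Millet, *Optimal decay for solutions of the Teukolsky equation on the Kerr metric for the full subextremal range $|a|<M$*, arXiv:2302.06946.

[MST] S. Mano, H. Suzuki, E. Takasugi, *Analytic solutions of the Teukolsky equation and their low frequency expansions*, Prog. Theor. Phys. 95 (1996).

[MZ1] S. Ma, L. Zhang, *Price's law for spin fields on a Schwarzschild background*, arXiv:2104.13809.

[MZ2] S. Ma, L. Zhang, *Sharp decay for Teukolsky equation in Kerr spacetimes*, arXiv:2111.04489.

[Pr] R. Price, *Nonspherical perturbations of relativistic gravitational collapse I, II*, Phys. Rev. D 5 (1972).

[Sb] J. Sbierski, *Instability of the Kerr Cauchy horizon under linearised gravitational perturbations*, arXiv:2201.12295.

[SS] B. Sahoo, A. Sen, *Classical and quantum results on logarithmic terms in the soft theorem in four dimensions*, arXiv:1808.03288.

[SSS] A. Saha, B. Sahoo, A. Sen, *Proof of the classical soft graviton theorem in $D=4$*, arXiv:1912.06413.

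[ST] Y. Shlapentokh-Rothman, R. Teixeira da Costa, *Boundedness and decay for the Teukolsky equation on Kerr in the full subextremal range*, arXiv:2007.07211 and arXiv:2302.08916.

[Sz] J. Szeftel, *Kerr stability in the full subextremal range*, arXiv:2609.40068.

[Te] S. Teukolsky, *Perturbations of a rotating black hole I*, Astrophys. J. 185 (1973).
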